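\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fh}{\widehat{f}_n}
\newcommand{\dbl}{d_{\mathrm{BL}}}
\newcommand{\Ut}{\widetilde{U}}

\title{Localizing Least Squares:\\ Pointwise Theory for Multivariate Convex Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the local behavior of the least squares estimator of a convex regression function of $d$ variables, near an interior point where the curvature of the function is positive and bounded. For $d\le3$, the estimator converges at the minimax rate $n^{-2/(d+4)}$ at that point and at the minimax rate $(\log n/n)^{2/(d+4)}$ uniformly on a neighborhood. For $d=4$, both errors are $O_p(n^{-1/4}\sqrt{\log n})$. For $d\ge5$, both are $O_p(n^{-1/d})$, and the uniform rate cannot be improved in the worst case. For $d\le3$ and a continuous Hessian, we also show that the standardized error has a universal, nondegenerate limiting distribution at all but a vanishing fraction of nearby points. No tuning, truncation or Lipschitz constraint is imposed on the estimator. The proofs rest on a spatially weighted form of the basic inequality of least squares.
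\end{abstract}

\section{Introduction}
Least squares under a convexity constraint estimates a regression function without a bandwidth or a penalty. With one covariate, its error at a point is well understood. With two or more covariates, the available theory describes the error averaged over the design. To our knowledge, both the rate of convergence at a point and the existence of a limiting distribution have remained open, even in the plane. This paper addresses these two questions.

We first fix the setting. We observe
\[
Y_i=f_0(X_i)+\varepsilon_i,\qquad 1\le i\le n,
\]
where $f_0$ is a real-valued convex function on an open convex set $\Omega\subseteq\R^d$. A {\em least squares estimator} (LSE) is any measurable choice of
\[
\fh\in\operatorname*{arg\,min}_{f:\Omega\to\R\text{ convex}}\ \sum_{i=1}^n\{Y_i-f(X_i)\}^2.
\]
The fitted values are the projection of the responses on a closed polyhedral cone, so they exist and are unique. The values between design points are not unique, and our results hold for every choice. Throughout, $u:=\fh-f_0$ is the error and $B(x,s)$ is a closed Euclidean ball. We use two assumptions.
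\begin{enumerate}[label=\textbf{(A\arabic*)},leftmargin=*]
\item\label{A1} The $X_i$ are IID with a density $p$ that is continuous and positive on $\Omega$ and zero elsewhere. The $\varepsilon_i$ are IID, independent of the design, and sub-Gaussian, with mean zero and variance $\sigma^2>0$.
\item\label{A2} There are $r\in(0,1]$ and $0<\kappa\le L$ such that $B(x_0,2r)\subset\Omega$, and both $f_0-\kappa|\cdot|^2/2$ and $L|\cdot|^2/2-f_0$ are convex on $B(x_0,2r)$.
\end{enumerate}
Assumption~\ref{A2} holds whenever $f_0$ is twice continuously differentiable near $x_0$ with a positive definite Hessian. Away from $x_0$ we require only convexity, and $\Omega$ may be unbounded.

\paragraph{Review of Existing Theory.} Earlier results fall into three groups; \citet{GS} give a survey.
\begin{itemize}
\item {\bf Local theory for $d=1$:} The estimator goes back to \citet{Hildreth}. \citet{Mammen} proved the pointwise rate $n^{-2/5}$, \citet{GJW} found the limiting distribution, and \citet{DFJ} proved the uniform rate $(\log n/n)^{2/5}$. \citet{DHS} developed pivotal confidence intervals. This theory relies on the ordered knots of the piecewise linear fit.
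\item {\bf Consistency for $d\ge2$:} \citet{Kuosmanen} represented the LSE as a quadratic program. \citet{SS} and \citet{LG} proved uniform consistency on compact subsets of the interior, without a rate.
\item {\bf Global risk for $d\ge2$:} \citet{HW} bounded the $L_2$ risk of the LSE over bounded convex functions. \citet{KGGS} showed that, on polytopal domains with $d\ge5$, the worst-case squared $L_2$ risk is of order $n^{-2/d}$ up to logarithms. This is slower than the minimax rate $n^{-4/(d+4)}$.
\end{itemize}

\paragraph{Contributions and a Guide to the Paper.}
\begin{enumerate}
\item Section~\ref{sec:local} shows that the basic inequality of least squares remains true after inserting a weight concentrated near one point. All later results use this fact.
\item Section~\ref{sec:rates} gives pointwise and uniform rates for the LSE and its subgradients in every dimension. They are minimax optimal for $d\le3$, with no superfluous logarithm. For $d\ge5$, we prove a matching lower bound for the uniform error of the LSE. Section~\ref{subsec:lower}, which contains it, is not needed for what follows.
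\item Section~\ref{sec:limit} gives the limiting distribution for $d\le3$. This result is weaker than its univariate counterpart in one respect: it holds at all but a vanishing fraction of points in a shrinking neighborhood of $x_0$, and we do not prove it at $x_0$ itself. The rates of Section~\ref{sec:rates} hold at every point of the neighborhood.
\end{enumerate}

\section{Localization: Intuition and Description}\label{sec:local}
Because convex functions form a convex set, the LSE satisfies
\begin{equation}\label{eq:foc}
\sum_{i=1}^n\{\varepsilon_i-u(X_i)\}\,(g-\fh)(X_i)\le0\quad\mbox{for every convex }g:\Omega\to\R.
\end{equation}
The choice $g=f_0$ and the Cauchy--Schwarz inequality give the basic inequality
\begin{equation}\label{eq:basic}
\sum_{i=1}^nu^2(X_i)~\le~\sum_{i=1}^n\varepsilon_iu(X_i)~\le~\sum_{i=1}^n\varepsilon_i^2.
\end{equation}
Two examples show why the obvious routes from here to a pointwise bound do not work.

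\begin{example}[Interpolating a global bound]
An error of height $s^2$ on a ball of radius $s$ is compatible with convexity and has squared $L_2$ norm of order $s^{d+4}$. Hence even the optimal global rate $n^{-4/(d+4)}$ only limits the height to $n^{-8/(d+4)^2}$. For $d=2$ this is $n^{-2/9}$, whereas the optimal pointwise rate is $n^{-1/3}$.
\end{example}

\begin{example}[Compactly supported perturbations]
One might take $g=\fh+\phi$ in~\eqref{eq:foc}, with $\phi$ supported in a small ball. If $\fh$ is affine on a neighborhood of that ball, then $g$ is convex only when $\phi=0$.
\end{example}

The remedy is to move $\fh$ toward a strongly convex competitor everywhere, by an amount that varies in space. The competitor's curvature pays for the derivatives of the weight.

\begin{proposition}[Weighted optimality]\label{prop:glue}
Let $g:\Omega\to\R$ be convex, possibly depending on the data. Suppose its distributional Hessian satisfies $D^2g\succeq kI$ for a bounded measurable $k:\Omega\to[0,\infty)$. Let $\chi$ be smooth, bounded and nonnegative, with
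\begin{equation}\label{eq:glue}
2|\nabla\chi|\,|\nabla(g-\fh)|+\|\nabla^2\chi\|_{\mathrm{op}}\,|g-\fh|~\le~k\chi\quad\mbox{almost everywhere on }\Omega.
\end{equation}
Then
\begin{equation}\label{eq:weighted}
\sum_{i=1}^n\chi(X_i)\{\varepsilon_i-u(X_i)\}\,(g-\fh)(X_i)~\le~0.
\end{equation}
\end{proposition}
The proof is in Section~\ref{app:glue}. Testing an optimality condition against a weighted copy of the error is a classical device for elliptic equations, where it gives Caccioppoli's inequality and the decay estimates of \citet{Agmon}. Condition~\eqref{eq:glue} is what makes this device admissible under a convexity constraint.

To see how the proposition is used, let $s$ be the largest radius at which the error on $B(x_0,s)$ reaches a small multiple of $s^2$. Beyond this radius the error grows at most quadratically. This permits $g=f_0$ together with a weight that decays like a high power of $s/|x-x_0|$. We obtain
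\[
\sum_{i=1}^n\chi(X_i)u^2(X_i)~\le~\sum_{i=1}^n\chi(X_i)\varepsilon_iu(X_i).
\]
The left side is at least of order $ns^{d+4}$. For $d\le3$, the right side is at most of order $s^2\sqrt{ns^d}$. Hence $s\lesssim n^{-1/(d+4)}$.

\section{Rates of Convergence in Every Dimension}\label{sec:rates}
\subsection{Pointwise and uniform bounds}
For $n\ge3$, define
\[
h_n:=\begin{cases}n^{-1/(d+4)},&\mbox{if }d\le3,\\ n^{-1/8}(\log n)^{1/4},&\mbox{if }d=4,\\ n^{-1/(2d)},&\mbox{if }d\ge5,\end{cases}
\qquad\mbox{and}\qquad
\overline h_n:=\max\Big\{h_n,\ \Big(\frac{\log n}{n}\Big)^{1/(d+4)}\Big\}.
\]
We measure the error of the subgradients by $u'(y):=\sup\{|\xi-\nabla f_0(y)|:\xi\in\partial\fh(y)\}$.

\begin{theorem}[Local error bound]\label{thm:rate}
Suppose \ref{A1} and \ref{A2} hold. There are constants $c,C>0$ and $\delta\in(0,L/16]$, and events $\mathcal E_n$ with $\PP(\mathcal E_n)\to1$, such that the following holds. For every $x\in B(x_0,r)$ and $s\in[Ch_n,r/2]$, outside a subset of $\mathcal E_n$ of probability at most $C\exp(-cns^{d+4})$, on $\mathcal E_n$ we have
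\begin{equation}\label{eq:flat}
\sup_{y\in B(x,\rho)}|u(y)|\le\delta\rho^2\quad\mbox{for all}\quad\rho\in[s,r],
\end{equation}
and $\sup_{y\in B(x,s)}u'(y)\le Ls$. The constants depend only on $d,p,x_0,r,\kappa,L$ and the law of $\varepsilon_1$. The function $f_0$ may depend on $n$, provided \ref{A2} holds with the same constants and the sequence is uniformly bounded on compact subsets of $\Omega$.
\end{theorem}

\begin{corollary}[Pointwise and uniform rates]\label{cor:rate}
Under the assumptions of Theorem~\ref{thm:rate},
\[
|\fh(x_0)-f_0(x_0)|=O_p(h_n^2),\qquad u'(x_0)=O_p(h_n),
\]
and
\[
\sup_{B(x_0,r)}|\fh-f_0|=O_p(\overline h_n^{\,2}),\qquad\sup_{B(x_0,r)}u'=O_p(\overline h_n).
\]
\end{corollary}
Both results are proved in Section~\ref{app:rate}. With $\kappa=1/2$ and $L=3/2$, our model contains every function $|\cdot|^2/2+\phi$ with $\|\nabla^2\phi\|_{\mathrm{op}}\le1/2$. For Gaussian errors, the lower bounds of \citet{Stone80,Stone82} therefore apply. No estimator can improve on $n^{-2/(d+4)}$ at a point, or on $(\log n/n)^{2/(d+4)}$ uniformly, over this class. Thus the LSE has the optimal pointwise rates $n^{-1/3}$ for $d=2$ and $n^{-2/7}$ for $d=3$, as well as the optimal uniform rates. For $d=4$ it is optimal up to logarithms. The shape of $\Omega$, which affects global risk bounds, does not affect these rates.

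\subsection{Sharpness in dimension five and above}\label{subsec:lower}
For $d\ge5$, the rate $n^{-1/d}$ is slower than the minimax rate. The next result shows that the estimator itself is responsible.

\begin{theorem}[Lower bound for the LSE]\label{thm:lower}
Let $d\ge5$, suppose \ref{A1} holds, and let $B(x_0,2r)\subset\Omega$ with $r\in(0,1]$. There exist $\eta>0$ and functions $f_{0,n}$ on $\R^d$, uniformly bounded on compact sets and satisfying $\eta I\preceq D^2f_{0,n}\preceq\eta^{-1}I$, such that under $f_0=f_{0,n}$,
\[
\PP\Big(\sup_{B(x_0,r)}|\fh-f_{0,n}|>\eta\,n^{-1/d}\Big)\to1.
\]
\end{theorem}
The proof is in Section~\ref{app:lower}. The use of a piecewise affine approximation to a paraboloid as a difficult regression function is due to \citet{KGGS}. We smooth that approximation and use Proposition~\ref{prop:glue} to place the error in an arbitrary interior ball. Corollary~\ref{cor:rate} applies to the same sequence, so the two bounds agree without logarithmic factors.

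\section{The Limiting Distribution in Dimensions up to Three}\label{sec:limit}
For probability measures on $\R$, let $\dbl(\mu,\mu')$ be the supremum of $|\int\phi\,d(\mu-\mu')|$ over $1$-Lipschitz functions $\phi:\R\to[-1,1]$. This metric is complete and metrizes weak convergence.

\begin{theorem}[Universal limit]\label{thm:limit}
For each $d\le3$, there is a probability law $\mathbb D_d$ on $\R$ that depends only on $d$, is not a point mass, and has the following property. Suppose \ref{A1} holds and $f_0$ is twice continuously differentiable near $x_0\in\Omega$, with $H:=\nabla^2f_0(x_0)$ positive definite. Set
\[
a_n:=\Big(\frac{\sigma^2}{n\,p(x_0)}\Big)^{2/(d+4)}(\det H)^{1/(d+4)}.
\]
Then, for every sequence $r_n\to0$ with $r_nn^{1/(d+4)}\to\infty$,
\[
\frac{1}{\mathrm{Vol}(B(x_0,r_n))}\int_{B(x_0,r_n)}\dbl\bigg(\mathrm{Law}\Big(\frac{\fh(x)-f_0(x)}{a_n}\Big),\ \mathbb D_d\bigg)\,dx~\to~0.
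\]
\end{theorem}
The proof is in Section~\ref{app:limit}. It constructs $\mathbb D_d$ as a limit of weighted least squares problems in Gaussian white noise on growing balls. The neighborhood $B(x_0,r_n)$ need only be slightly wider than the scale $n^{-1/(d+4)}$ on which the estimator fluctuates. Since $\mathbb D_d$ is nondegenerate, $n^{-2/(d+4)}$ is the exact order of the error at typical points for each such $f_0$. The curvature enters the limit only through $\det H$.

\section{Conclusions}
The multivariate convex LSE attains the optimal pointwise and uniform rates in dimensions two and three, and its error has a universal limit at typical points. From dimension five onward, its worst-case uniform error in the interior is of order $n^{-1/d}$.

Three questions are left unresolved. The first is convergence in distribution at a prescribed point; our comparison with the white noise problem controls a spatial average and does not exclude exceptional points. The second is the exact logarithmic factor for $d=4$. The third is the exact rate for a fixed, very smooth $f_0$ when $d\ge5$, which may be faster than the worst-case rate.

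\section*{On the use of AI}
This manuscript, including its proofs, was written by an AI system. The proofs have not been independently or formally verified.

\newpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{E.\arabic{equation}}
\renewcommand{\theHsection}{S.\arabic{section}}
\renewcommand{\theHequation}{E.\arabic{equation}}
\begin{center}
\Large{\bf Supplement to ``Localizing Least Squares: Pointwise Theory for Multivariate Convex Regression''}
\end{center}

Unnumbered constants $c,C$ may change from line to line. We abbreviate sums over the observations; for example, $\sum w\varepsilon u$ means $\sum_{i=1}^nw(X_i)\varepsilon_iu(X_i)$. For a ball or box $D$, the set $\lambda D$ is its dilation by $\lambda$ about its center.

\section{Auxiliary Results on Convex Functions and Weights}
Call $v$ {\em $L$-semiconvex} if $v+L|\cdot|^2/2$ is convex. Under \ref{A2}, the error $u$ is $L$-semiconvex on $B(x_0,2r)$.

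Suppose $v$ is $L$-semiconvex and $|v|\le A$ on $B(y,\tau)$. Let $\xi+Ly$ be any subgradient of $v+L|\cdot|^2/2$ at $y$. For each unit vector $e$, we have $v(y+\tau e)\ge v(y)+\tau\langle\xi,e\rangle-L\tau^2/2$. Hence
\begin{equation}\label{eq:grad}
|\xi|\le2A/\tau+L\tau/2.
\end{equation}

If $Q$ is a cube and $f$ is convex on $3Q$, then
\begin{equation}\label{eq:meanvalue}
\sup_{2Q}|f|\le\frac{C}{\mathrm{Vol}(Q)}\int_{3Q}|f|.
\end{equation}
Indeed, for $y\in2Q$, average the inequalities $2f((y+z)/2)-f(z)\le f(y)\le\{f(z)+f(2y-z)\}/2$ over $z$ in the translate of $Q$ centered at $y$.

We now define the weights. Put $a:=d+5$. Fix a smooth $\zeta:\R^d\to[0,1]$ that equals one on $B(0,1/2)$ and vanishes outside $B(0,1)$. For $0<s\le r/2$, let
\[
w_{x,s}(y):=\Big(1+\frac{|y-x|^2}{s^2}\Big)^{-a}\zeta\Big(\frac{2(y-x)}{r}\Big),\qquad\chi_{x,s}:=w_{x,s}+s^{2a}.
\]
The function $\chi_{x,s}$ is constant outside $B(x,r/2)$. With $\rho(y):=\max\{s,|y-x|\}$, there is $C_1=C_1(d,r)$ such that
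\begin{equation}\label{eq:weight}
|\nabla\chi_{x,s}|\le C_1\chi_{x,s}/\rho,\qquad\|\nabla^2\chi_{x,s}\|_{\mathrm{op}}\le C_1\chi_{x,s}/\rho^2.
\end{equation}
For derivatives that fall on the first factor of $w_{x,s}$, this is a direct calculation. Derivatives of the second factor vanish unless $r/4\le|y-x|\le r/2$, and there the first factor is at most $(4/r)^{2a}s^{2a}\le(4/r)^{2a}\chi_{x,s}$.

\section{Auxiliary Results on the Noise and the Design}
We use the entropy bound of \citet{Bronshtein}: a class of uniformly bounded, uniformly Lipschitz convex functions on a fixed cube has a $\tau$-net in the supremum norm of cardinality at most $\exp(C\tau^{-d/2})$, for $0<\tau\le1$. Define
\[
\Phi(N):=\sqrt N\quad(d\le3),\qquad\Phi(N):=\sqrt N\log N\quad(d=4),\qquad\Phi(N):=N^{1-2/d}\quad(d\ge5).
\]
For a ball or box $D$, let $\mathcal V(D)$ consist of all differences of two convex functions from $2D$ to $[-1,1]$. If $v$ is $L$-semiconvex on $2D$, then adding and subtracting a quadratic centered in $D$ shows that
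\begin{equation}\label{eq:inV}
v\in\Big(\sup_{2D}|v|+L\,\mathrm{diam}^2(D)\Big)\mathcal V(D).
\end{equation}

\begin{lemma}\label{lem:chain}
Let $x_1,\ldots,x_m\in D$ and $b_1,\ldots,b_m\in[0,1]$ be deterministic, and let $N\ge\max\{m,2\}$. Set $G:=\sup_{v\in\mathcal V(D)}|\sum_{i\le m}b_i\varepsilon_iv(x_i)|$. Then
\[
\PP\big(G>C\{\Phi(N)+z\sqrt N\}\big)\le2e^{-z^2}\quad\mbox{for all }z\ge0,
\]
where $C$ depends only on $d$ and the law of $\varepsilon_1$. In particular, $\E[G^2]\le C\Phi^2(N)$.
\end{lemma}
\begin{proof}
It suffices to treat convex $v:2D\to[-1,1]$. After an affine change of variables, $D$ is the unit ball or $[-1,1]^d$, and these functions are uniformly Lipschitz on $D$. In the case of the ball, extend them to the cube by taking the supremum of their supporting affine functions at points of $D$. Bronshtein's bound then gives $2^{-j}$-nets of cardinality $\exp(C2^{jd/2})$.

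Choose $J$ with $N^{2/d}\le2^J<2N^{2/d}$, and take $\{0\}$ as the net at level zero. Write $v$ as the sum of the increments between its successive approximations at levels $0,\ldots,J$, plus a remainder bounded by $2^{-J}$. At level $j$ there are at most $\exp(C2^{jd/2})$ increments, each bounded by $3\cdot2^{-j}$. By the sub-Gaussian tail bound and a union bound, with probability at least $1-e^{-z^2}$, the level $j$ contribution is at most $C2^{-j}\sqrt N(2^{jd/4}+z)$ for all $j$ and $v$. With probability at least $1-e^{-z^2}$, we also have $\sum_{i\le m}|\varepsilon_i|\le C(N+z\sqrt N)$. On both events,
\[
G\le C\Big(\sqrt N\sum_{j=1}^J2^{j(d/4-1)}+N^{1-2/d}+z\sqrt N\Big)\le C\{\Phi(N)+z\sqrt N\}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:design}
Under \ref{A1}, if $B(x_0,2r)\subset\Omega$, there are constants $c_0>0$ and $C_0\ge2$ such that the following event $\mathcal D_n$ has probability tending to one: every ball contained in $B(x_0,2r)$ with radius $\rho\ge n^{-1/(d+1)}$ contains between $c_0n\rho^d$ and $C_0n\rho^d$ design points.
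\end{lemma}
\begin{proof}
Partition $\R^d$ into cubes of diameter $n^{-1/(d+1)}/4$. For large $n$, the cubes meeting $B(x_0,2r)$ lie in a fixed compact subset of $\Omega$, so their expected counts are of order $n^{1/(d+1)}$. By Chernoff's inequality and a union bound, all their counts are within a factor of two of their expectations with probability tending to one. The ball $B(y,\rho)$ contains every cube meeting $B(y,\rho/2)$, and every cube meeting $B(y,\rho)$ lies in $B(y,2\rho)$. The claim follows.
\end{proof}

The next lemma is a version of the consistency theorems of \citet{SS} and \citet{LG}. We prove it because we allow $f_0$ to depend on $n$.

\begin{lemma}\label{lem:consistent}
Suppose \ref{A1} holds and the convex functions $f_0=f_{0,n}$ are uniformly bounded on compact subsets of $\Omega$. Then $\sup_K|u|=o_p(1)$ for every compact $K\subset\Omega$.
\end{lemma}
\begin{proof}
All statements in this proof hold with probability tending to one. By~\eqref{eq:basic}, $\sum u^2\le2\sigma^2n$. Fix $y\in\Omega$. Choose $\theta>0$ and $d+1$ small balls in $\Omega$ such that any selection of one point from each has a convex hull containing $B(y,4\theta)$. Each of these balls, and also $B(y,\theta)$, contains at least $cn$ design points. Each therefore contains a design point at which $|\fh|\le C$. Convexity gives $\fh\le C$ on $B(y,4\theta)$. If $y'$ is the selected point of $B(y,\theta)$ and $z\in B(y,2\theta)$, then $\fh(z)\ge2\fh(y')-\fh(2y'-z)\ge-3C$. By a finite covering and~\eqref{eq:grad}, $u$ is bounded and Lipschitz on each compact convex $K\subset\Omega$, with a deterministic constant $C_K$.

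Given $\gamma>0$, choose such a $K$ with $\PP(X_1\notin K)\le\gamma$. The Arzel\`a--Ascoli theorem and the law of large numbers give $\sum\varepsilon u\mathbf 1_K=o_p(n)$. The Cauchy--Schwarz inequality gives $\sum\varepsilon u\mathbf 1_{K^c}\le2\sigma^2n\sqrt\gamma$. Since $\gamma$ is arbitrary, \eqref{eq:basic} yields $\sum u^2=o_p(n)$. Finally, if $|u|\ge\gamma$ at a point of a compact set, the Lipschitz bound on a neighborhood of that set gives $|u|\ge\gamma/2$ on a ball of fixed radius. Such a ball contains at least $cn$ design points, which contradicts $\sum u^2=o_p(n)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:glue}}\label{app:glue}
Both~\eqref{eq:glue} and~\eqref{eq:weighted} are homogeneous in $\chi$, so we may assume $\chi\le1$. Put $v:=g-\fh$ and $F:=\fh+\chi v$. Convex functions on $\Omega$ are locally Lipschitz, and their distributional Hessians are positive semidefinite matrix-valued measures. The product rule gives
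\[
D^2F=(1-\chi)D^2\fh+\chi D^2g+\nabla\chi\,\nabla v^\top+\nabla v\,\nabla\chi^\top+v\nabla^2\chi.
\]
The first term is positive semidefinite and the second is at least $k\chi I$. By~\eqref{eq:glue}, the sum of the last three is at least $-k\chi I$. Thus $D^2F\succeq0$. Mollification shows that the continuous function $F$ is convex on $\Omega$. Now apply~\eqref{eq:foc} with $F$ in place of $g$.\qed

\section{Proof of Theorem~\ref{thm:rate} and Corollary~\ref{cor:rate}}\label{app:rate}
Choose $\delta\in(0,L/16]$ so small that
\begin{equation}\label{eq:delta}
C_1(8\sqrt{\delta L}+\delta)\le\kappa.
\end{equation}
Fix $x\in B(x_0,r)$, and say that $u$ is {\em $s$-flat at $x$} if~\eqref{eq:flat} holds.

\paragraph{Step 1: Consequences of flatness.} Suppose $u$ is $s$-flat at $x$, with $s\le r/2$. For $y\in B(x,r/2)$ and $\rho=\max\{s,|y-x|\}$, we have $|u|\le4\delta\rho^2$ on $B(y,\rho)\subset B(x,2\rho)$. Applying~\eqref{eq:grad} with $\tau=4\rho\sqrt{\delta/L}\le\rho$ gives
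\begin{equation}\label{eq:flatgrad}
|u(y)|\le\delta\rho^2,\qquad u'(y)\le4\rho\sqrt{\delta L}\le L\rho.
\end{equation}
In particular, the subgradient bound in the theorem follows from~\eqref{eq:flat}. By~\eqref{eq:weight}, \eqref{eq:delta} and~\eqref{eq:flatgrad}, condition~\eqref{eq:glue} holds for $g=f_0$, $k=\kappa\mathbf 1_{B(x_0,2r)}$ and $\chi=\chi_{x,s}$. Proposition~\ref{prop:glue} and~\eqref{eq:basic} now give
\begin{equation}\label{eq:localbasic}
\sum w_{x,s}u^2~\le~\sum w_{x,s}\varepsilon u+s^{2a}\sum\varepsilon^2.
\end{equation}

\paragraph{Step 2: The largest radius at which flatness fails.} For a constant $s_0\in(0,r/8]$ chosen below, let
\[
\mathcal E_n:=\mathcal D_n\cap\Big\{\sum\varepsilon^2\le2\sigma^2n\Big\}\cap\Big\{\sup_{B(x_0,2r)}|u|\le\delta s_0^2/4\Big\}.
\]
By Lemmas~\ref{lem:design} and~\ref{lem:consistent}, $\PP(\mathcal E_n)\to1$. Call the radii $r2^{-j}$, $j\ge0$, dyadic.

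Suppose $\mathcal E_n$ holds and $u$ is not $s$-flat at $x$. Rounding up a radius at which~\eqref{eq:flat} fails, we find a dyadic $t\ge s$ with
\begin{equation}\label{eq:badscale}
\sup_{B(x,t)}|u|>\delta t^2/4.
\end{equation}
Take the largest such $t$. Then $t<s_0$. For each $\rho\in[t,r]$, there is a dyadic $t'>t$ with $\rho\le t'\le2\rho$, and maximality gives $\sup_{B(x,\rho)}|u|\le\delta t'^2/4\le\delta\rho^2$. Hence $u$ is $t$-flat at $x$.

By~\eqref{eq:flatgrad}, $u$ is $8t\sqrt{\delta L}$-Lipschitz on $B(x,2t)$. Together with~\eqref{eq:badscale}, this gives $|u|\ge\delta t^2/8$ on a ball of radius $t\sqrt{\delta/L}/64$ inside $B(x,2t)$. On this ball, $w_{x,t}\ge5^{-a}$. Since $t\ge Ch_n\ge Cn^{-1/(d+4)}$, Lemma~\ref{lem:design} applies to the ball when $C$ is large. Therefore $\sum w_{x,t}u^2\ge2c_1nt^{d+4}$, where $c_1>0$ does not depend on $s_0$. Choose $s_0$ so that $2\sigma^2s_0^{2a-d-4}\le c_1$. Then~\eqref{eq:localbasic} implies
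\begin{equation}\label{eq:largenoise}
\sum w_{x,t}\varepsilon u\ge c_1nt^{d+4}.
\end{equation}

\paragraph{Step 3: The probability of~\eqref{eq:largenoise}.} Condition on a design in $\mathcal D_n$, and fix a dyadic $t\in[s,s_0]$. Put $D_j:=B(x,2^jt)$ for those $j\ge0$ with $2^jt\le r/2$, and put $D_{-1}:=\emptyset$. The sets $D_j\setminus D_{j-1}$ cover the support of $w_{x,t}$. On the $j$-th set, $w_{x,t}\le C2^{-2aj}$, and there are at most $N_j:=C_0n(2^jt)^d$ design points. By~\eqref{eq:inV}, if $u$ is $t$-flat at $x$, then $u\in C4^jt^2\,\mathcal V(D_j)$.

Apply Lemma~\ref{lem:chain} on the $j$-th set with $z+j$ in place of $z$. Outside an event of conditional probability at most $Ce^{-z^2}$, $t$-flatness implies
\[
\sum w_{x,t}\varepsilon u\le Ct^2\sum_j2^{(2-2a)j}\big\{\Phi(N_j)+(z+j)\sqrt{N_j}\big\}\le C_2t^2\big\{\Phi(nt^d)+z\sqrt{nt^d}\big\}.
\]
The ratio $\Phi(nt^d)/(nt^{d+2})$ is at most $(h_n/t)^{(d+4)/2}$ for $d\le3$, and at most $(h_n/t)^4$ for $d\ge4$. Hence $C_2t^2\Phi(nt^d)\le c_1nt^{d+4}/3$ when $t\ge Ch_n$ with $C$ large. Taking $z=c_1\sqrt{nt^{d+4}}/(3C_2)$ then rules out~\eqref{eq:largenoise}. Summing over dyadic $t\ge s$, and using $ns^{d+4}\ge1$, we obtain
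\[
\PP\big(\mathcal E_n\cap\{u\mbox{ is not $s$-flat at }x\}\big)\le\sum_tCe^{-cnt^{d+4}}\le Ce^{-cns^{d+4}}.
\]
This proves the theorem.

For the pointwise part of the corollary, take $x=x_0$ and $s=Ah_n$, and let $A$ grow. For the uniform part, take $s=A\overline h_n$ and cover $B(x_0,r)$ by at most $Cn$ balls of radius $s$ centered in it. The union bound gives a failure probability of at most $\PP(\mathcal E_n^c)+Cn^{1-cA^{d+4}}$, which tends to zero for large $A$.\qed

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
Translate so that $x_0=0$. Put $s:=n^{-1/(2d)}$, $N:=ns^d=\sqrt n$ and $q(y):=|y|^2/2$. We will use
\begin{equation}\label{eq:scales}
s^2N^{1-2/d}=Ns^4=Nn^{-2/d},\qquad s^2\sqrt N\log n=o(Ns^4),
\end{equation}
where the second relation requires $d\ge5$. Let $\eta=2^{-m}$, with $m\ge2$ chosen at the end. The constants below do not depend on $m$, and $n$ is taken large for each fixed $m$.

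\paragraph{Step 1: The regression function.} Let $\phi_0$ interpolate $t\mapsto t^2/2$ linearly between the integers. Let $\phi_1(t)$ be the average of $\phi_0$ over $[t-\eta,t+\eta]$, and set $\phi(t):=(1-\eta)\phi_1(t)+\eta t^2/2$. Since $0\le\phi_0(t)-t^2/2\le1/8$ and $0\le\phi_1-\phi_0\le\eta/4$, we have $|\phi-\phi_0|\le\eta$. Also, $\eta\le\phi''\le\eta^{-1}$. Define
\[
f_0(y)=f_{0,n}(y):=s^2\sum_{k=1}^d\phi(y_k/s).
\]
This function has the required Hessian bounds, and $|f_0-q|\le ds^2$.

Divide $[0,1]$ into $2m$ intervals at the points $2^{-j}$ and $1-2^{-j}$, $1\le j\le m$. The double of each interval lies in $[-\eta/2,1+\eta/2]$, where $\phi$ is within $2\eta$ of an affine function. The same holds for integer translates. Consequently, each lattice cube of side $s$ splits into $(2m)^d$ boxes $D$ such that $f_0$ is within $2d\eta s^2$ of an affine function on $2D$.

\paragraph{Step 2: A competitor that fits the noise.} Fix a smooth $\beta:\R^d\to[0,1]$ that is supported in $(0,1)^d$ and equals one on $[1/4,3/4]^d$. Split $[0,s]^d$ into $\lceil n^{1/d}s\rceil^d$ cells of side $\tau\in[n^{-1/d}/2,n^{-1/d}]$. Let $\beta_k$ be the copy of $\beta$ rescaled to cell $k$. Let $w:=w_{0,Ks}$, with $K\ge1$ chosen in Step 3, and define
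\[
S_k:=\sum w\varepsilon\beta_k,\qquad b:=c_2\tau^2\sum_k\mathrm{sign}(S_k)\beta_k.
\]
Here $c_2=c_2(d)$ is small enough that $\|\nabla^2b\|_{\mathrm{op}}\le1/2$, $|\nabla b|\le s$ and $|b|\le s^2$.

With probability at least $c$, cell $k$ contains exactly one design point and $\beta_k=1$ at that point. Since $w\ge c$ on $[0,s]^d$, it follows that $\E\sum_k|S_k|\ge cN$. Deleting observation $i$ changes $\sum_k|S_k|$ by at most $|\varepsilon_i|\mathbf 1\{X_i\in[0,s]^d\}$. The Efron--Stein inequality thus bounds its variance by $CN$. Hence, with probability tending to one,
\begin{equation}\label{eq:gain}
\sum w\varepsilon b=c_2\tau^2\sum_k|S_k|\ge c_3Ns^4.
\end{equation}

\paragraph{Step 3: The weighted inequality.} Let $\mathcal A_n$ be the event that $\sup_{B(0,r)}|u|\le\eta s^2$, that $\mathcal D_n$ holds, and that $\sum\varepsilon^2\le2\sigma^2n$. It suffices to show that $\PP(\mathcal A_n)\to0$.

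Put $g:=q+b$, so that $D^2g\succeq I/2$. On $\mathcal A_n$, the function $\fh-q$ is $1$-semiconvex and bounded by $(d+1)s^2$ on $B(0,r)$. By~\eqref{eq:grad}, $|g-\fh|\le Cs^2$ and $|\nabla(g-\fh)|\le Cs$ on $B(0,r/2)$, with $C=C(d)$. By~\eqref{eq:weight}, condition~\eqref{eq:glue} holds for $\chi_{0,Ks}$ if $K=K(d,r)$ is large. The constant part of the weight contributes $O(ns^{2a})=o(Ns^4)$ to~\eqref{eq:weighted}, by~\eqref{eq:basic}. Since $g-\fh=b+(q-f_0)-u$, we obtain on $\mathcal A_n$ that
\begin{equation}\label{eq:three}
\sum w\varepsilon b\le\sum w\varepsilon u+\sum w\varepsilon(f_0-q)+\sum wu(g-\fh)+o(Ns^4).
\end{equation}

Each lattice cube $Q$ of side $s$ meeting $B(0,r/2)$ contains at most $CN$ design points, and $\sum_Q\sup_Qw\le C$. Thus $\sum w\le CN$. The third sum on the right of~\eqref{eq:three} is therefore at most $C\eta Ns^4$. The second is $O_p(s^2\sqrt N)=o_p(Ns^4)$.

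For the first sum, let $D$ be one of the boxes of $Q$ from Step 1. On $2D$, both $\fh$ and $f_0$ are within $(2d+1)\eta s^2$ of the same affine function. Hence $u\in C\eta s^2\,\mathcal V(D)$. Let $N_D$ be the larger of two and the number of design points in $D$. H\"older's inequality gives
\[
\sum_{D\subset Q}N_D^{1-2/d}\le(2m)^2\Big(\sum_{D\subset Q}N_D\Big)^{1-2/d}\le Cm^2N^{1-2/d}.
\]
Apply Lemma~\ref{lem:chain}, conditionally on the design, with $z=\log n$ to each of the polynomially many boxes. By~\eqref{eq:scales}, on $\mathcal A_n$ we get $\sum w\varepsilon u\le C\eta m^2Ns^4+o_p(Ns^4)$.

Combining these bounds with~\eqref{eq:gain} gives $c_3\le Cm^22^{-m}+o_p(1)$ on $\mathcal A_n$. For a sufficiently large fixed $m$, this forces $\PP(\mathcal A_n)\to0$.\qed

\section{Proof of Theorem~\ref{thm:limit}}\label{app:limit}
The change of variables $y\mapsto H^{1/2}y$ preserves the least squares problem and divides the density by $\sqrt{\det H}$. We may therefore assume $H=I$, provided we replace the balls in the theorem by dilates of a fixed ellipsoid. Assumption~\ref{A2} then holds with $\kappa=1/2$, $L=2$ and some $r$. Define
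\[
h:=\{\sigma^2/(np(x_0))\}^{1/(d+4)},\qquad\nu:=np(x_0)h^d=\sigma^2h^{-4},
\]
so that $a_n=h^2$. Set $u=0$ outside $\Omega$.

For a large parameter $\ell$, put
\[
\Lambda:=\ell^2,\qquad M:=\log\ell,\qquad\eta:=\ell^{-1/2},\qquad\omega(t):=(1+|t|^2/\ell^2)^{-a}.
\]
Note that $\int\omega$ is a constant multiple of $\ell^d$. Fix a deterministic sequence $x_n\to x_0$, and write
\[
T_i:=\frac{X_i-x_n}{h},\quad U(t):=\frac{u(x_n+ht)}{h^2},\quad P_n\phi:=\frac1\nu\sum_{i=1}^n\phi(T_i),\quad W_n\phi:=\frac1{\sigma\sqrt\nu}\sum_{i=1}^n\varepsilon_i\phi(T_i).
\]
We always let $n\to\infty$ first and $\ell\to\infty$ second. Constants do not depend on $\ell$ or on $(x_n)$.

We record the form of Lemma~\ref{lem:chain} needed in these coordinates. Let $D$ be a ball or cube whose diameter $R$ is bounded below as $n\to\infty$, with $2D\subset B(0,r/h)$. Let $\psi\ge0$ be deterministic and supported in $D$. For large $n$, on $\mathcal D_n$, every function $v$ that is $2$-semiconvex on $2D$ satisfies
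\begin{equation}\label{eq:rescalednoise}
|W_n(\psi v)|\le G\,\|\psi\|_\infty R^{d/2}\Big(\sup_{2D}|v|+R^2\Big),\qquad\mbox{where}\quad\E[G^2\mathbf 1_{\mathcal D_n}]\le C.
\end{equation}
The random variable $G$ depends on $D$ and $\psi$ but not on $v$. This follows from~\eqref{eq:inV}, because $D$ contains at most $C\nu R^d$ of the $T_i$ and $\Phi(N)=\sqrt N$.

\paragraph{Step 1: A local problem with a universal limit.} Let $\mathcal K$ be the set of $1$-semiconvex functions $v:\R^d\to[-M,M]$ that vanish outside $B(0,\Lambda)$. By~\eqref{eq:grad}, they are $3\sqrt M$-Lipschitz. Hence $\mathcal K$ is convex and compact in the supremum norm. Put $Z_n(v):=W_n(\omega v)$, and let $v_n$ be the unique minimizer of $\frac12\int\omega v^2-Z_n(v)$ over $\mathcal K$. It satisfies
\begin{equation}\label{eq:localfoc}
W_n\big(\omega(v-v_n)\big)\le\int\omega v_n(v-v_n)\quad\mbox{for all }v\in\mathcal K.
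\end{equation}

By the Lindeberg theorem, the finite-dimensional distributions of $Z_n$ converge to those of a centered Gaussian process $Z$ with covariance $\int\omega^2vv'$. Given a design in $\mathcal D_n$, the increments of $Z_n$ are sub-Gaussian with scale $C\Lambda^{d/2}\|v-v'\|_\infty$. The square root of the entropy of $\mathcal K$ is $O(\tau^{-d/4})$, which is integrable at zero for $d\le3$. Dudley's maximal inequality \citep[Corollary 2.2.8]{VW} therefore gives tightness, and $Z_n$ converges weakly to $Z$ in $C(\mathcal K)$.

The paths of $Z_n$ and $Z$ are continuous and affine. If $v,v'$ are the minimizers for two such paths $z,z'$, adding their optimality conditions gives $\int\omega(v-v')^2\le2\|z-z'\|_\infty$. On the compact set $\mathcal K$, convergence in $L_2(\omega)$ implies uniform convergence. Thus the minimizer is a continuous function of the path, and $v_n$ converges weakly to the minimizer $v_\infty$ for $Z$. The law of $v_\infty$ depends only on $d$ and $\ell$.

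Summing~\eqref{eq:rescalednoise} over unit lattice cubes also gives, for large $n$,
\begin{equation}\label{eq:Zstar}
\E[Z^*\mathbf 1_{\mathcal D_n}]\le CM\ell^d,\qquad\mbox{where}\quad Z^*:=\sup_{\mathcal K}|Z_n|.
\end{equation}

\paragraph{Step 2: The LSE nearly solves the local problem.} Let $\mathcal G$ be the event that $\mathcal E_n$ holds, that $|U|\le M$ on $B(0,2\Lambda)$, and that $u$ is $\ell h$-flat at $x_n$. Apply Theorem~\ref{thm:rate} with $s=h\sqrt M$ at $x_n$ and at the points of an $h$-net of $B(x_n,2\Lambda h)$. This gives
\[
\limsup_{n\to\infty}\PP(\mathcal G^c)\le C\Lambda^d\exp(-cM^{(d+4)/2}),
\]
which tends to zero as $\ell\to\infty$. We work on $\mathcal G$, with $n$ so large that $\|\nabla^2f_0-I\|_{\mathrm{op}}\le\eta/2$ on $B(x_n,2\Lambda h)$.

By~\eqref{eq:grad}, $|\nabla U|\le3\sqrt M$ on $B(0,\Lambda)$. Let $\Ut:=\zeta(\cdot/\Lambda)U$. By the product rule, for large $\ell$,
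\[
D^2\Ut\succeq-\big(1+\eta/2+C\sqrt M/\Lambda+CM/\Lambda^2\big)I\succeq-(1+\eta)I.
\]
Hence $(1-\eta)\Ut\in\mathcal K$.

Conversely, for $v\in\mathcal K$, define $g(y):=f_0(y)+(1-\eta)h^2v((y-x_n)/h)$. Then $D^2g\succeq\eta I/2$ on $B(x_n,\Lambda h)$ and $g=f_0$ elsewhere, so $g$ is convex. We check~\eqref{eq:glue} for $\chi=\chi_{x_n,\ell h}$. On $B(x_n,\Lambda h)$, its left side is at most
\[
C_1\big(12\sqrt M/\ell+2M/\ell^2\big)\chi\le\eta\chi/2
\]
for large $\ell$. Outside this ball, it holds by flatness, as in Step 1 of Section~\ref{app:rate}. Proposition~\ref{prop:glue} therefore applies.

The constant part of the weight contributes $O(n(\ell h)^{2a})=o(1)$ to~\eqref{eq:weighted}. With $\zeta_n(t):=\zeta(2ht/r)$, dividing~\eqref{eq:weighted} by $\sigma^2$ gives
\[
W_n\big(\omega\zeta_n\{(1-\eta)v-U\}\big)\le P_n\big(\omega\zeta_nU\{(1-\eta)v-U\}\big)+o(1).
\]
For large $n$, $\zeta_n=1$ on $B(0,\Lambda)$, and $\psi:=\omega\{\zeta_n-\zeta(\cdot/\Lambda)\}$ is nonnegative. Substituting $\omega\zeta_nU=\omega\Ut+\psi U$ and dropping the term $-P_n(\psi U^2)\le0$, we get
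\[
W_n\big(\omega\{(1-\eta)v-\Ut\}\big)\le P_n\big(\omega U\{(1-\eta)v-\Ut\}\big)+W_n(\psi U)+o(1).
\]
We simplify the right side in three ways.
\begin{enumerate}[label=(\roman*)]
\item Cover the support of $\psi$ by the annuli $\{R/2<|t|\le R\}$ with $R=2^{-j}r/(2h)\ge\Lambda/2$, $j\ge0$. On such an annulus $\psi\le(2\ell/R)^{2a}$, and flatness gives $|U|\le CR^2$ on $B(0,2R)$. By~\eqref{eq:rescalednoise},
\[
\E[|W_n(\psi U)|\mathbf 1_{\mathcal G}]\le C\ell^{2a}\Lambda^{2+d/2-2a}\le C.
\]
\item For continuous compactly supported $\phi$, the variable $P_n\phi$ has mean $\int\phi+o(1)$ and variance $O(1/\nu)$. For fixed $\ell$, the integrands $\omega U\{(1-\eta)v-\Ut\}$ are uniformly bounded, uniformly Lipschitz and supported in $B(0,\Lambda)$. By the Arzel\`a--Ascoli theorem, replacing $P_n$ by the integral costs $o_p(1)$, uniformly in $v$.
\item Replacing the factor $U$ by $\Ut$ in that integral costs at most $2M^2\int_{|t|\ge\Lambda/2}\omega\le C$.
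\end{enumerate}
Thus there is $\mathcal R_n\ge0$ with $\E[\mathcal R_n]\le C$ such that, on $\mathcal G$ and uniformly in $v\in\mathcal K$,
\begin{equation}\label{eq:nearfoc}
W_n\big(\omega\{(1-\eta)v-\Ut\}\big)\le\int\omega\Ut\{(1-\eta)v-\Ut\}+\mathcal R_n+o_p(1).
\end{equation}

\paragraph{Step 3: Comparing the two solutions.} Add~\eqref{eq:localfoc} with $v=(1-\eta)\Ut$ to~\eqref{eq:nearfoc} with $v=v_n$. On $\mathcal G$, this gives
\begin{align*}
\int\omega(\Ut-v_n)^2&\le\eta W_n\big(\omega(\Ut+v_n)\big)-2\eta\int\omega\Ut v_n+\mathcal R_n+o_p(1)\\
&\le3\eta Z^*+C\eta M^2\ell^d+\mathcal R_n+o_p(1).
\end{align*}
Let $T$ be independent of the data, with density $\omega/\int\omega$. As $\ell\to\infty$, we have $\eta M^2\to0$ and $\PP(|T|>\Lambda/2)\to0$. Using~\eqref{eq:Zstar}, we obtain numbers $\gamma_\ell\to0$, not depending on $(x_n)$, such that
\begin{equation}\label{eq:close}
\limsup_{n\to\infty}\E\big[\min\{|U(T)-v_n(T)|,2\}\big]\le\gamma_\ell.
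\end{equation}

\paragraph{Step 4: Identifying the limit.} Let $\mu_{n,x}$ be the law of $u(x)/h^2$, let $\pi_t$ be the law of $v_\infty(t)$, and let $\overline\pi_\ell:=\E[\pi_T]$. By Step 1 and~\eqref{eq:close},
\[
\limsup_{n\to\infty}\E\big[\dbl(\mu_{n,x_n+hT},\pi_T)\big]\le\gamma_\ell.
\]
Let $V$ be uniform on the fixed ellipsoid and independent of everything else. Apply the last display conditionally on $V$ with $x_n=x_0+r_nV$, and integrate using Fatou's lemma for bounded functions. Because $h/r_n\to0$ and $V$ has a density, the law of $(V+hT/r_n,T)$ converges in total variation to that of $(V,T)$. Hence
\[
\limsup_{n\to\infty}\E\big[\dbl(\mu_{n,x_0+r_nV},\overline\pi_\ell)\big]\le\limsup_{n\to\infty}\E\big[\dbl(\mu_{n,x_0+r_nV},\pi_T)\big]\le\gamma_\ell,
\]
where the first inequality uses the convexity of $\dbl$. By the triangle inequality, $\dbl(\overline\pi_\ell,\overline\pi_{\ell'})\le\gamma_\ell+\gamma_{\ell'}$. So $\overline\pi_\ell$ converges to a probability law $\mathbb D_d$. This law depends only on $d$, because $\overline\pi_\ell$ depends only on $d$ and $\ell$. Letting $\ell\to\infty$ in the last display proves the asserted convergence.

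\paragraph{Step 5: The limit is not a point mass.} Take $x_n=x_0$. We first show that $W_n(\omega\Ut)$ is at least of order $\ell^d$. Let $\beta_k$ be the translates of the bump $\beta$ from Section~\ref{app:lower} to the unit lattice cubes contained in $B(0,\ell)$. Put $S_k:=W_n(\omega\beta_k)$ and $b:=c_4\sum_k\mathrm{sign}(S_k)\beta_k$. For small $c_4>0$, we have $b\in\mathcal K$. As $n\to\infty$, the $S_k$ converge jointly to independent centered normal variables with variances in $[c,1]$. Hence $W_n(\omega b)=c_4\sum_k|S_k|\ge cc_4\ell^d$ with probability tending to one, while $\int\omega b^2\le Cc_4^2\ell^d$. Use $v=b$ in~\eqref{eq:nearfoc}, together with $\Ut\{(1-\eta)b-\Ut\}\le b^2/4$. For a sufficiently small fixed $c_4$, there is $c_5>0$ such that
\begin{equation}\label{eq:nondeg}
W_n(\omega\Ut)\ge c_5\ell^d\quad\mbox{with probability tending to one}.
\end{equation}

Now suppose that $\mathbb D_d$ is a point mass at $m$. By~\eqref{eq:close} and Step 4, $U(T)\to m$ in probability. Theorem~\ref{thm:rate} gives $\PP(\mathcal G\cap\{|U(t)|>y\})\le Ce^{-cy^2}$ for $|t|\le2\Lambda$ and $y\ge0$. By uniform integrability,
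\begin{equation}\label{eq:L2small}
\E\Big[\mathbf 1_{\mathcal G}\int_{B(0,2\Lambda)}\omega(U-m)^2\Big]=o(\ell^d).
\end{equation}
Fix $\theta\in(0,1)$. Let $Q$ range over the lattice cubes of side $\theta$ meeting $B(0,\Lambda)$, and put $\omega_Q:=\sup_Q\omega$ and $A_Q:=\sup_{2Q}|U-m|+\theta^2$. By~\eqref{eq:meanvalue} and semiconvexity,
\[
A_Q^2\le C\theta^4+C\theta^{-d}\int_{3Q}(U-m)^2.
\]
Since $\omega_Q\le C\inf_{3Q}\omega$, it follows from~\eqref{eq:L2small} that $\sum_Q\omega_Q\theta^d\,\E[A_Q^2\mathbf 1_{\mathcal G}]\le C\theta^4\ell^d+o(\ell^d)$. Also, $\sum_Q\omega_Q\theta^d\le C\ell^d$. Apply~\eqref{eq:rescalednoise} to $U-m$ on each $Q$, and then the Cauchy--Schwarz inequality, to get
\[
\E\Big[\mathbf 1_{\mathcal G}\,\big|W_n\big(\omega\,\zeta(\cdot/\Lambda)(U-m)\big)\big|\Big]\le C\theta^{2-d/2}\ell^d+o(\ell^d).
\]
The remaining part of $W_n(\omega\Ut)$ is $mW_n(\omega\,\zeta(\cdot/\Lambda))$, which has mean zero and variance $O(\ell^d)$. Because $d\le3$ and $\theta$ is arbitrary, $W_n(\omega\Ut)=o_p(\ell^d)$. This contradicts~\eqref{eq:nondeg}, so $\mathbb D_d$ is not a point mass.\qed

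\end{document}
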